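# Optimal decay and Price's law for linearized gravity on subextremal Kerr

Claude

*Autonomous unpublished manuscript*

**Abstract.** Andersson, Bäckdahl, Blue and Ma proved that on slowly rotating Kerr, linearized metrics in outgoing radiation gauge with data of size $r^{-7/2}$ decay like $r^{-1}t^{-3/2+\epsilon}$. We prove the optimal rate $r^{-1}t^{-5/2+\epsilon}$ for all $|a|<M$. For data of size $r^{-p}$ with any $p>1$, we prove local decay $t^{-\min(p+2,7)+\epsilon}$ modulo gauge and the linearized Kerr family. For $p>5$ we obtain Price's law $t^{-7}$ for the metric, with its leading term.

## 1. Introduction

We follow the conventions of [ABBM], with $M=1$ and $|a|<1$. Let $(v,r,\theta,\phi)$ be ingoing Kerr coordinates, and put $\Delta=r^2-2r+a^2$, $\zeta=r-ia\cos\theta$ and
$$\mathcal V=\Delta\partial_r+2(r^2+a^2)\partial_v+2a\partial_\phi,\qquad e=\partial_\theta+i\csc\theta\,\partial_\phi+ia\sin\theta\,\partial_v .$$
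Tensors are measured by their components in the tetrad $l=\mathcal V/(\sqrt2|\zeta|^2)$, $n=-\partial_r/\sqrt2$, $m=e/(\sqrt2\zeta)$.

Let $t=v-\kappa(r)$ be the hyperboloidal time of [ABBM], where $\kappa=2r+4\log r+O(1)$. Put $\tilde t=v-\kappa/2-10$. The asymptotically flat initial slice is $\Sigma=\{\tilde t=0\}$, and $\mathcal M=\{\tilde t\ge0,\ r\ge r_+\}$.

A *solution* is a smooth real symmetric tensor $h$ on $\mathcal M$ whose linearized Ricci tensor $\mathrm{Ric}'[h]$ vanishes. It is in *outgoing radiation gauge* (ORG) if $h(n,\cdot)=0$ and $\operatorname{tr}h=0$. Set
$$\|h\|_{k,p}=\sum_{i\le k}\sup_\Sigma r^{p+i}|\nabla^ih| .$$
By Sobolev embedding, the $H^{k+2}_7(\Sigma)$ norm of [ABBM] controls $\|h\|_{k,7/2}$.

### Previous results

* Andersson–Bäckdahl–Blue–Ma [ABBM, Theorem 1.1] prove $|h|\lesssim r^{-1}t^{-3/2+\epsilon}\|h\|_{H^k_7}$ in ORG for $|a|\ll1$. For $|a|<1$ their result is conditional on integrated estimates for the Teukolsky equation. Estimates of that type were later proved by Shlapentokh-Rothman and Teixeira da Costa [ST].
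* Häfner–Hintz–Vasy [HHV] prove linear stability for all $|a|<1$. For $1<p<2$ they obtain local decay $t^{-p+\epsilon}$ modulo gauge and linearized Kerr.
* Hintz [H] and Szeftel [S] prove nonlinear stability for all $|a|<1$. The local rate in [H] is $t^{-2-\epsilon}$, and an improvement to $t^{-3}$ is described there.
* For the Teukolsky scalars, Price's law $t^{-7}$ is due to Ma–Zhang [MZ] for $|a|\ll1$ and to Millet [Mi] for $|a|<1$.

### New results

Below, $|a|<1$ and $\epsilon>0$ are arbitrary, $q=\min(p,5)$, and $k,C$ depend only on $a,p,\epsilon$. The tensor $h$ is a solution with $\|h\|_{k,p}<\infty$. The estimates hold on $\{t\ge10\}$. On each set $\{r\le R\}$ they also hold for any prescribed number of derivatives, after increasing $k$ and $C$.

**Theorem 1 (radiation gauge).** If $p>2$ and $h$ is in ORG, then
$$|h|\le C\Big(r^{-1}(t+r)^{1-p+\epsilon}+\frac{r^2}{(t+r)^3}\,t^{1-q+\epsilon}\Big)\|h\|_{k,p}.$$
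In particular, $|h|\le C\,r^{-1}t^{-5/2+\epsilon}\|h\|_{H^k_7(\Sigma)}$.

**Theorem 2 (decay modulo gauge).** If $p>1$, there are a vector field $X$ and a linearized Kerr metric $\dot g$, with $\dot g=0$ when $p>2$, such that
$$|h-\dot g-\mathcal L_Xg|\le C\,\frac{r^2}{(t+r)^3}\,t^{1-q+\epsilon}\,\|h\|_{k,p}.$$

The local rate is thus $t^{-p-2+\epsilon}$ for the fall-off considered in [HHV], a gain of two powers. It is $t^{-11/2+\epsilon}$ for the fall-off considered in [ABBM].

**Theorem 3 (Price's law).** If $p>5$, there are $\delta>0$, a vector field $X$ and a stationary ORG solution $h_\infty$ such that, on each set $\{r\le R\}$,
$$h=\mathcal L_Xg+t^{-7}h_\infty+O(t^{-7-\delta}).$$
If $p>8$ and $h$ is in ORG, one may take $X=0$.

**Theorem 4 (optimality).** Let $p>1$. Each of the following holds for some ORG solution with $\|h\|_{k,p}<\infty$ for all $k$.

* (a) $t^{p-1}h$ converges locally to a nonzero stationary tensor.
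* (b) The gauge-invariant Weyl scalar $\psi_0[h]$ is not $O(t^{-p-2-\epsilon})$ at some fixed spatial point.

So the exponent $5/2$ in Theorem 1 cannot be increased. For $p\le5$, no choice of gauge improves the local exponent $p+2$ of Theorem 2 in $C^2$.

The results are linear, and do not imply those of [H, S]. Unlike [HHV], we do not track the number of derivatives.

### Method

We write $h$ as the sum of a gauge term, a linearized Kerr metric, a metric generated by a Hertz potential, and a remainder $O(v^{-N})$. Hertz potentials are due to Chrzanowski, Kegeles–Cohen and Wald [C, KC, W2], and decompositions of this kind appear in [GHZ, HT]. The potential is usually found mode by mode; see [BGL].

Two steps make the decomposition quantitative. Lemma 7 inverts the relevant operator in physical space with no loss of decay. Lemma 9 is an asymptotic form of Wald's theorem [W1] that $\psi_0,\psi_4$ determine a perturbation up to gauge and Kerr parameters.

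## 2. Notation and quoted results

On quantities of spin weight $s$, put
$$\eth=\partial_\theta+i\csc\theta\,\partial_\phi-s\cot\theta,\qquad \eth'=\partial_\theta-i\csc\theta\,\partial_\phi+s\cot\theta,$$
$$D=\eth+ia\sin\theta\,\partial_v,\qquad D'=\eth'-ia\sin\theta\,\partial_v,\qquad \Lambda=r(\partial_r+\kappa'\partial_v).$$
Thus $\Lambda$ is $r\partial_r$ at fixed $t$. We write $Z^I$ for products of $r\partial_v,r\partial_r,\eth,\eth'$, and $W^I$ for products of $\partial_v,\Lambda,\eth,\eth'$.

We write $f\in S^\beta(\Omega)$ if $|Z^If|\lesssim r^\beta$ on $\Omega$ for all $I$. A field in $S^\beta(\Sigma)$ has *data of order $\beta$*. For the wave equations below, this is equivalent to the Cauchy data $(f,\partial_vf)$ being symbols of orders $(\beta,\beta-1)$. The notation $O(v^{-\infty})$ includes all derivatives.

We argue as though all norms $\|h\|_{k,p}$ were finite. Each step bounds finitely many derivatives of its output by finitely many weighted derivatives of its input. For (M1) and (M2) below, this follows from the uniform boundedness principle. Moreover, $O(v^{-\infty})$ is needed only to a finite order. Hence a single norm $\|h\|_{k,p}$ enters each final estimate. If only that norm is finite, $X$ has finite regularity, as high as desired for large $k$.

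### Teukolsky equations

Let $\psi_0,\psi_4$ be the extreme linearized Weyl scalars. They annihilate every $\mathcal L_Xg$ and every linearized Kerr metric. With $c=ia\cos\theta\,\partial_v$, put
$$\mathcal R_s=\mathcal V\partial_r+2(1-s)(r-1)\partial_r+2(1-2s)r\partial_v,\qquad \mathcal A_s=DD'-2(2s-1)c,$$
and $T_s=\mathcal R_s+\mathcal A_s$. On spin weight $2$ define the real-linear operator
$$Pf=D^4\bar f+12\,\partial_vf .$$
For a solution $h$ and $u=\zeta^4\psi_0[h]$, the Teukolsky equations and the Teukolsky–Starobinsky identity [ABBM, §§3.4–3.5] read
$$T_2u=0,\qquad T_{-2}\psi_4=0,\qquad P\bar\psi_4=\partial_r^4u. \tag{1}$$

The relations $D'D-DD'=2s+4c$ and $[D,[D,c]]=0$, and the Leibniz rule, give the classical identities
$$\overline{\mathcal A_2f}=(\mathcal A_{-2}-4)\bar f,\qquad \mathcal A_2D^4=D^4(\mathcal A_{-2}-4),\qquad \partial_r^4\mathcal R_2=(\mathcal R_{-2}+4)\partial_r^4 .$$
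Therefore
$$T_2P=PT_2,\qquad T_{-2}\,\overline{\partial_r^4f}=\overline{\partial_r^4T_2f}. \tag{2}$$

### Hertz potentials

Let $\Theta$ be the GHP connection and $\rho',\tau,\tau'$ the usual spin coefficients. For $\Phi$ of GHP type $\{4,0\}$, define
$$\begin{aligned}H\Phi=16\operatorname{Re}\Big(\Big\{&n_an_b(\Theta_{\bar m}-\tau')(\Theta_{\bar m}+3\tau')+\bar m_a\bar m_b(\Theta_n-\rho')(\Theta_n+3\rho')\\
&-n_{(a}\bar m_{b)}\big[(\Theta_n-\rho'+\bar\rho')(\Theta_{\bar m}+3\tau')+(\Theta_{\bar m}-\tau'+\bar\tau)(\Theta_n+3\rho')\big]\Big\}\Phi\Big).\end{aligned}$$
This tensor is in ORG. If $T_2\Phi=0$, then by [C, KC, W2] (see [BGL, (1.20)–(1.23)]),
$$\mathrm{Ric}'[H\Phi]=0,\qquad \zeta^4\psi_0[H\Phi]=P\Phi,\qquad \overline{\psi_4[H\Phi]}=\partial_r^4\Phi. \tag{3}$$

For arbitrary $\Phi$, the errors in (3) have the form $BT_2\Phi$, where $B$ is a real-linear differential operator with stationary symbol coefficients. To see this, use coordinates $(\tilde t,r,\theta,\phi)$. There the coefficient of $\partial_{\tilde t}^2$ in $T_2$ is comparable to $-r^2$. Divide each error operator by $T_2$, leaving a remainder with at most one $\partial_{\tilde t}$. The remainder annihilates all solutions, whose Cauchy data are arbitrary, so it is zero.

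The components of $r^2H\Phi$ are second-order expressions in $D'$ and $r\partial_r$ with $S^0$ coefficients, and their conjugates. Since $r\partial_r=\Lambda-r\kappa'\partial_v$,
$$H:S^\beta\to S^{\beta-2},\qquad |H\Phi|\lesssim\sum_{j\le2}\sum_{|I|\le2}r^{j-2}|W^I\partial_v^j\Phi|. \tag{4}$$

### The far zone

Let $\mathcal F=\mathcal M\cap\{v\le1.9\,r+c_0\}$, where $c_0$ is an arbitrarily large constant.

**Lemma 5.** Consider a solution of $T_su=0$, or of the linearized Einstein equation in harmonic gauge. If it has data of order $\beta$, it lies in $S^\beta(\mathcal F)$.

*Proof.* Use the coordinates $x^0=v-r$ and $x=r\omega$, $\omega\in S^2$, and rescale them by $\lambda^{-1}$. Away from $x=0$, the rescaled equations converge smoothly as $\lambda\to\infty$ to wave equations with Minkowski principal part. The slice $\Sigma$ converges to $\{x^0=0\}$.

The set $\{1\le|x|\le2,\ 0\le x^0\le0.9|x|\}$ lies strictly inside the domain of dependence of $\{0.05\le|x|\le5\}$. So local energy estimates and Sobolev embedding apply uniformly in $\lambda$. They also cover the remaining compact part of $\mathcal F$. ∎

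### Two analytic inputs

We use the following consequences of [Mi, Theorems 1.1 and 1.2]. They hold for all $|a|<1$, on $\{t\ge t_1\}$ for some constant $t_1$.

**(M1)** If $T_2u=0$ with data of order $2-p$, where $3<p<4$, then for all $j$ and $\epsilon>0$,
$$|\partial_v^ju|\lesssim v^\epsilon r^4v^{-5}t^{3-p-j}.$$
A solution of $T_{-2}u=0$ with data of order less than $-1$ is bounded.

**(M2)** If $T_2u=0$ with compactly supported data, the displayed estimate holds with $p=5$. There are also $\delta>0$ and a smooth stationary $F$ such that $u=v^{-7}F+O(v^{-7-\delta})$ on each $\{r\le R\}$.

Millet's slice is a Boyer–Lindquist slice near infinity. A time translate of it lies in $\mathcal F$, so Lemma 5 supplies the required data, which we extend smoothly across the horizon. Statement (M2) combines his remainder estimate with his explicit Price-law leading term; compare [MZ, Theorem 1.1].

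The second input is the $r^p$ estimate [ABBM, Lemmas 5.6 and 5.7], applied to $T_2$ as in §7.2 there. These two lemmas are unconditional for $|a|<1$.

**(R)** Let $T_2u=0$ with data of order $2-p$, where $p>3$, and let $1<\alpha<\min(2,2p-5)$. Suppose that on each $\{r\le R\}$ all derivatives of $u$ are bounded and square integrable. Then for each $I$ there is an $R$ such that
$$\sup_{t'}\int_{\mathcal M\cap\{t=t',\ r\ge R\}}r^{\alpha-2}|\Lambda W^I(ru)|^2\,dr\,d\omega$$
is bounded in terms of the data and these local norms.

## 3. Teukolsky decay for all fall-off rates

Put $t_+=\max(t,1)$ and $\nu=t_++r$. On $\mathcal M$, $\nu$ is comparable to $v$.

**Proposition 6.** Let $T_2u=0$ with data of order $2-p$, where $p>1$ is not an integer. Then on $\mathcal M$, for all $I$ and $j$,
$$|W^I\partial_v^ju|\lesssim\mu_j:=\begin{cases}r^4\nu^{-5}t_+^{3-q-j+\epsilon},&q+j>3,\\ r^4\nu^{-2-q-j+\epsilon},&q+j<3.\end{cases}$$
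If $p>5$, there are $\delta>0$ and a smooth stationary $F$ such that all derivatives of $u-v^{-7}F$ are $O(v^{-7-\delta})$ on each $\{r\le R\}$.

*Proof.* Steps 1–3 treat $p>3$.

*Step 1: time integrals.* The use of time integrals follows [AAG]. Suppose $p>4$. In coordinates $(\tilde t,r,\theta,\phi)$, write $T_2=L_0+L_1\partial_v+L_2\partial_v^2$, with each $L_i$ tangent to $\Sigma$. Up to a second-order operator in $r\partial_r,\eth,\eth'$ with $S^{-1}$ coefficients, $L_0$ equals
$$(r\partial_r)^2-3r\partial_r+\eth\eth'.$$
This model has the integer indicial roots $\ell+2$ and $1-\ell$, for $\ell\ge2$. By the Fourier transform in $\log r$, it is an isomorphism $r^\beta H^2\to r^\beta L^2$ on $\mathbb R_{\log r}\times S^2$ for $\beta\notin\mathbb Z$.

Cut off the perturbation to large $r$. A Neumann series and elliptic regularity then give a symbol $u_0$ of order $3-p+\epsilon$ on $\Sigma$ with
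$$L_0u_0=-L_1u-L_2\partial_vu\qquad\text{for large }r.$$
Let $\tilde u$ solve $T_2\tilde u=0$ with Cauchy data $(u_0,u|_\Sigma)$. Then $u-\partial_v\tilde u$ has compactly supported data.

Iterating gives $u=\partial_v^i\tilde u+u_c$. Here $u_c$ has compactly supported data, and $\tilde u$ has data of order $2-p'$ with $p'=p-i-\epsilon\in(3,4)$. So (M1) and (M2) give, for every non-integer $p>3$,
$$|\partial_v^ju|\lesssim v^\epsilon r^4v^{-5}t^{3-q-j}\qquad(t\ge t_1). \tag{5}$$
For $p>5$ they also give $u=v^{-7}F+O(v^{-7-\delta})$ locally.

*Step 2: local derivatives.* The operators $\partial_v,\partial_\phi,\mathcal A_s$ commute with $T_s$ and preserve the order of the data. Also
$$\eth\eth'=\mathcal A_s-2a\partial_v\partial_\phi-a^2\sin^2\theta\,\partial_v^2+2ias\cos\theta\,\partial_v .$$
By (M1) and elliptic regularity on spheres, all tangential derivatives (products of $\partial_v,\eth,\eth'$) of $u$ are bounded on $\{r\le R\}$. The same holds for any solution $\psi$ of $T_{-2}\psi=0$ with data of order less than $-1$.

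Apply $\partial_r^j$ to the equation for such a $\psi$. This shows that
$$\big(\mathcal V+(6+2j)(r-1)\big)\partial_r^{j+1}\psi$$
is a combination of tangential derivatives of $\psi,\dots,\partial_r^j\psi$. The field $\mathcal V$ commutes with tangential derivatives, and its backward flow stays in $\{r\le R\}$ until it meets $\Sigma$. The zeroth-order coefficient is positive, since $r\ge r_+>1$; this is the red-shift. Integration and induction on $j$ give:
$$\text{all derivatives of }\psi\text{ are bounded on each }\{r\le R\}. \tag{6}$$

By (2), this applies to $\psi=\overline{\partial_r^4u}$. Hence all derivatives of $u$ are bounded on $\{r\le R\}$. Now use
$$\|f\|_{C^j}\lesssim\|f\|_{C^0}^{1-j/K}\|f\|_{C^K}^{j/K} \tag{7}$$
on unit time slabs, with $K$ large. Applied to $u$, it shows that all derivatives of $u$ are locally $O(v^{-5})$. Applied to $u-v^{-7}F$, it proves the last assertion of the proposition, with a smaller $\delta$.

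*Step 3: global derivatives.* Now (R) applies. Put $b=(\alpha-1)/2>0$. Cauchy–Schwarz and Sobolev embedding on spheres give, at fixed $(t,\omega)$ in $\mathcal M$,
$$\big|W^I(ru)|_{r=r_2}-W^I(ru)|_{r=r_1}\big|\lesssim r_1^{-b}\qquad(R\le r_1\le r_2). \tag{8}$$
Starting from $r=R$ or from $\Sigma$, we see that every $W^I(ru)$ is bounded on $\mathcal M$. This proves the estimate for $t\le t_1$.

For $t\ge t_1$, apply (7) to $r\partial_v^ju$ on dyadic shells at fixed $t$, in the variables $(\log r,\omega)$. This extends (5) to $W^I\partial_v^ju$.

It remains to replace $v^\epsilon$ by $t^\epsilon$. Fix $K\ge1$ with $Kb\ge q+j-3$, and let $r_1=\max(R,t^K)$. For $r\le r_1$ we have $v^\epsilon\lesssim t^{K\epsilon}$. For $r\ge r_1$ use (8) and the bound at $r_1$. Since $K$ is independent of $\epsilon$, the estimate follows.

*Step 4: $1<p<3$.* If $p+j>3$, choose $i\le j$ with $3<p+i<4$ and apply the result to $\partial_v^iu$.

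Suppose $p+j<3$. For small $c_1>0$, the function $\tilde t+c_1r$ has timelike gradient. So the solution near a point with advanced time $v$ depends only on the data in $\{r\le Cv\}$. Cut off the data of $\partial_v^ju$ on $\{Cv\le r\le 2Cv\}$. As data of order $-1-\epsilon$, the result has seminorms $O(v^{3-p-j+\epsilon})$. The case $p=3+\epsilon$ now gives the bound $r^4v^{-5}\,v^{3-p-j+\epsilon}$. ∎

## 4. Inverting $P$

On $\mathbb R_v\times S^2$, let $|f|_j(v)$ be the supremum over the sphere of all tangential derivatives of $f$ of order at most $j$.

**Lemma 7.** The operator $P$ is bijective on tempered distributions of spin weight $2$ on $\mathbb R\times S^2$. For all $j,N$ there is a $j'$ such that
$$|P^{-1}f|_j(v)\lesssim\sup_{v'}\,(1+|v-v'|)^{-N}|f|_{j'}(v').$$

*Proof.* The operator $Kf=D^4\bar f$ commutes with $\partial_v$, and $K^2=D^4D'^4$. Hence
$$(K+12\partial_v)(K-12\partial_v)=(K-12\partial_v)(K+12\partial_v)=Q:=D^4D'^4-144\,\partial_v^2 .$$
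The operator $Q$ is complex-linear. Replace $\partial_v$ by $i\xi$ with $\xi$ real. Then $D_\xi^*=-D'_\xi$, so
$$\widehat Q(\xi)=D_\xi^4(D_\xi^4)^*+144\,\xi^2 .$$
This is a self-adjoint elliptic operator of order $8$ on $S^2$. It depends polynomially on $\xi$, and its principal symbol is independent of $\xi$.

We have $\widehat Q(\xi)\ge144\xi^2$. At $\xi=0$ its eigenvalues are $((\ell+2)!/(\ell-2)!)^2>0$, for $\ell\ge2$. So $\widehat Q(\xi)^{-1}$ exists for all real $\xi$ and is uniformly bounded on $L^2$. By elliptic estimates and the resolvent identity, it and all its $\xi$-derivatives are polynomially bounded on each $H^j(S^2)$.

Thus $Q$ is bijective on tempered distributions, and $P^{-1}=(K-12\partial_v)Q^{-1}$.

Given $j$ and $N$, choose $d$ so that $(1+\xi^2)^{-d}\widehat Q(\xi)^{-1}$ and its first $N+2$ derivatives are integrable in the operator norm of $H^j$. Its inverse Fourier transform $\mathcal G$ satisfies $\|\mathcal G(v)\|\lesssim(1+|v|)^{-N-2}$. Since $Q^{-1}f=\mathcal G*(1-\partial_v^2)^df$, Sobolev embedding gives the estimate. ∎

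## 5. Transport along $n$

The following triangular structure is used in [ABBM, GHZ]. We include a short proof.

**Lemma 8.** Let $\gamma$ be real and symmetric with $\gamma(n,\cdot)=0$. Write its remaining components as
$$(\gamma_1,\dots,\gamma_4)=(\gamma_{\bar m\bar m},\gamma_{m\bar m},\gamma_{l\bar m},\gamma_{ll}),$$
and let $(J_1,\dots,J_4)=(\psi_4,\mathrm{Ric}'_{nn},\mathrm{Ric}'_{n\bar m},\mathrm{Ric}'_{nl})[\gamma]$. Then
$$\big((r\partial_r)^2+b_i\,r\partial_r+c_i\big)\gamma_i=d_i\,r^2J_i+\sum_{j<i}Q_{ij}\gamma_j. \tag{9}$$
Here the $d_i$ are constants, and $b_i,c_i\in S^0$ are stationary. The $Q_{ij}$ are real-linear operators built from the $Z^I$, $|I|\le2$, with stationary $S^0$ coefficients.

*Proof.* In this gauge $\psi_4=(4\bar\zeta)^{-1}\partial_r^2(\bar\zeta\gamma_1)$, by [ABBM, Appendix A].

Each component of $\mathrm{Ric}'[\gamma]$ is a constant-coefficient combination of terms $B_1B_2\gamma_{\bullet\bullet}$. Each $B_i$ is a GHP derivative, or multiplication by one of $\rho,\rho',\tau,\tau'$ or their conjugates. All of these have boost weight at least $-1$. Those of weight $-1$ are $\Theta_n=-\partial_r/\sqrt2$, $\rho'$ and $\bar\rho'$, and they have spin weight $0$.

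The boost weights of $\gamma_1,\dots,\gamma_4$ are $0,0,1,2$, and that of $J_i$ is two less than that of $\gamma_i$. So $J_i$ contains no component of higher boost weight than $\gamma_i$. By spin weight, the only component of equal boost weight that it contains is $\gamma_i$. This component is acted on only by $\Theta_n,\rho',\bar\rho'$.

Finally, the principal symbol of $\mathrm{Ric}'$ at the covector $l_a$ is a nonzero multiple of $l_al_b\operatorname{tr}\gamma-2l_{(a}\gamma_{b)c}l^c$. Its $nn$, $n\bar m$ and $nl$ components are $-2\gamma_2$, $-\gamma_3$ and $-\gamma_4$. So the coefficient of $\partial_r^2\gamma_i$ is a nonzero constant. ∎

Next consider gauge fields. Write
$$X=f\partial_v+z\partial_r+\operatorname{Re}(w\bar e),$$
with $f,z$ real and $w$ of spin weight $1$. The one-form $\vartheta=-g(\partial_r,\cdot)=dv-a\sin^2\theta\,d\phi$ satisfies $\vartheta(X)=f$. Cartan's formula gives
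$$(\mathcal L_Xg)(\partial_r,\cdot)=g([\partial_r,X],\cdot)-df-\iota_Xd\vartheta .$$
In components,
$$\begin{aligned}
(\mathcal L_Xg)(\partial_r,\partial_r)&=-2\partial_rf,\\
(\mathcal L_Xg)(\partial_r,e)&=-|\zeta|^2\partial_rw+2ia\cos\theta\,w-Df+ia\sin\theta\,\partial_rf,\\
(\mathcal L_Xg)(\partial_r,\partial_v)&=-\partial_rz+a\sin\theta\operatorname{Im}\partial_rw-\partial_vf+g_{vv}\partial_rf .
\end{aligned}\tag{10}$$
So $(\mathcal L_Xg)(n,\cdot)$ can be prescribed by solving three ODEs in turn. The homogeneous solutions (compare [PSW]) are
$$f=f(v,\omega),\qquad w=\frac{\zeta w_0+Df}{\bar\zeta},\qquad z=z_0-r\partial_vf+a\sin\theta\operatorname{Im}w, \tag{11}$$
with $w_0,z_0$ independent of $r$.

## 6. An asymptotic form of Wald's theorem

Let $\mathcal C=\{1.4r\le v\le1.6r,\ v\ge1.4v_0\}$, with $v_0$ large.

**Lemma 9.** Let $\gamma\in S^{-p}(\mathcal C)$ be real and symmetric, where $p>1$ is not an integer. Suppose that $\mathrm{Ric}'[\gamma]$, $\psi_0[\gamma]$ and $\psi_4[\gamma]$ are $O(v^{-\infty})$. Then for every $N$ there are a linearized Kerr metric $\dot g$ and a vector field $X_0$ with
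$$\gamma-\dot g-\mathcal L_{X_0}g\in S^{-N}(\mathcal C).$$
If $p>2$, then $\dot g=0$ and $X_0\in S^{1-p}(\mathcal C)$.

*Proof.* Subtracting $\dot g+\mathcal L_Xg$ preserves the three curvature hypotheses. So it suffices to reach $S^{-p-1}$ and iterate.

Use $x^0=v-r$ and $x=r\omega$, and let $\eta$ be the Minkowski metric of these coordinates. Then $g-\eta\in S^{-1}$. Let $E=x^a\partial_a$. The region $\mathcal C$ is invariant under dilations by $\lambda\ge1$. Hence, for $\beta<b$,
$$E-b\text{ is bijective on }S^\beta(\mathcal C),\qquad (E-b)^{-1}f=-\int_1^\infty\lambda^{-b-1}f(\lambda\,\cdot)\,d\lambda. \tag{12}$$

*Step 1: the flat curvature gains one order.* Let $\Psi_0,\dots,\Psi_4\in S^{-p-2}$ be the linearized Weyl scalars of $\gamma$ with respect to $\eta$, in the flat spherical tetrad. Write $\equiv$ for equality modulo $S^{-p-3}$.

The Kerr and flat metrics and tetrads differ by $S^{-1}$. So $\Psi_0$, $\Psi_4$ and the flat linearized Ricci tensor are all $\equiv0$. Let $L,\underline L=\partial_{x^0}\pm\partial_{|x|}$. The flat Bianchi identities give, for $0\le i\le3$,
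$$(rL+4-i)\Psi_{i+1}\equiv\eth'\Psi_i,\qquad (r\underline L-i-1)\Psi_i\equiv\eth\Psi_{i+1}. \tag{13}$$

Split into the spherical harmonics $\ell\ge2$, $\ell=0$ and $\ell=1$. For $\ell\ge2$, ellipticity of $\eth$ and $\eth'$ gives in turn $\Psi_1\equiv0$, $\Psi_2\equiv0$ and $\Psi_3\equiv0$.

For the other parts, put $\sigma=x^0/r\in[0.4,0.6]$, so that
$$E=\tfrac{\sigma+1}2\,rL+\tfrac{\sigma-1}2\,r\underline L .$$
For $\ell=0$, (13) gives $(E+3)\Psi_2\equiv0$. Since $p>1$, (12) gives $\Psi_2\equiv0$.

For $\ell=1$, let $y=(\eth'\Psi_1,\Psi_2,\eth\Psi_3)^T$. On $\ell=1$ scalars $\eth\eth'=\eth'\eth=-2$, so (13) gives
$$(E+3)y\equiv\begin{pmatrix}-\sigma&1-\sigma&0\\ \frac{\sigma+1}2&0&\frac{\sigma-1}2\\0&-1-\sigma&\sigma\end{pmatrix}y .$$
The matrix has characteristic polynomial $\lambda^3-\lambda$, and $E\sigma=0$. Therefore
$$(E+2)(E+3)(E+4)y\equiv0 .$$
If $p>2$, (12) gives $y\equiv0$.

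Suppose $1<p<2$. Then (12) gives $(E+4)y\equiv0$. Applying (12) on $S^{-p-3}$, we find $y\equiv y_0$ with $y_0$ homogeneous of degree $-4$. Since $-p-3<-4$, $y_0$ solves the equations exactly.

The eigenvalue $-1$ of the matrix has eigenvector $(-1,1,1)^T$, and $rL+4$ annihilates the first component of $y_0$. As $L\sigma\neq0$, it follows that
$$y_0=r^{-4}(\mathbf c\cdot\omega)(-1,1,1)^T,\qquad\mathbf c\in\mathbb C^3 .$$

We remove this term with exact solutions. Write the Kerr family, with angular momentum vector $\mathbf a$, in Kerr–Schild Cartesian coordinates. These differ from our coordinates by symbols of order $0$. Let $\dot g$ be the derivative of the family in a direction $\dot{\mathbf a}$, and let $\mathbf b$ be a constant spatial translation field. Then $\dot g+\mathcal L_{\mathbf b}g\in S^{-2}$. Its leading part is a Lense–Thirring field plus a mass dipole. Its flat $\Psi_2$ is
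$$3(\mathbf b-i\dot{\mathbf a})\cdot\omega\,r^{-4}\pmod{S^{-5}},$$
as one reads off from $-(r-i\mathbf a\cdot\omega)^{-3}$. Choose $3(\mathbf b-i\dot{\mathbf a})=\mathbf c$ and subtract this solution from $\gamma$.

In either case, the flat linearized Riemann tensor of $\gamma$ now lies in $S^{-p-3}$.

*Step 2: radial gauge from infinity.* This is the Fock–Schwinger gauge. Using (12), define
$$\varphi=\tfrac12(E-1)^{-1}(x^ax^b\gamma_{ab})\in S^{2-p},\qquad X_b=(E-1)^{-1}(x^a\gamma_{ab}-\partial_b\varphi)\in S^{1-p}.$$
Then $(E-2)(x^bX_b-\varphi)=0$, so $x^bX_b=\varphi$. It follows that $\tilde\gamma=\gamma-\mathcal L_X\eta$ satisfies $x^a\tilde\gamma_{ab}=0$.

The tensors $\gamma$ and $\tilde\gamma$ have the same flat linearized Riemann tensor $R_{abcd}$. Differentiating the gauge condition gives, up to the sign convention for $R$,
$$2x^ax^cR_{abcd}=-E(E+1)\tilde\gamma_{bd}.$$
The left side is in $S^{-p-1}$, so $\tilde\gamma\in S^{-p-1}$ by (12). Also $\mathcal L_X(g-\eta)\in S^{-p-1}$. Hence $\gamma-\mathcal L_Xg\in S^{-p-1}$. ∎

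## 7. Proofs of Theorems 1–3

By decreasing $p$ slightly, we may assume it is not an integer. Let $u=\zeta^4\psi_0[h]$ and $\psi_4=\psi_4[h]$. By Lemma 5, $u\in S^{2-p}(\mathcal F)$ and $\psi_4\in S^{-2-p}(\mathcal F)$.

**Step 1: we may assume $h\in S^{-p}(\mathcal F)$.** If $h$ is in ORG, this holds with no change of gauge. Commute (9) with $v\partial_v,\eth,\eth'$ and integrate inward from $\Sigma$. Inside $\mathcal F$ the intervals of integration have bounded length in $\log r$, so Grönwall's inequality gives the claim.

Otherwise, solve $\Box Y_b=-\nabla^a(h_{ab}-\frac12g_{ab}\operatorname{tr}h)$ with zero Cauchy data. Then $h+\mathcal L_Yg$ is in harmonic gauge and has data of order $-p$, so Lemma 5 applies.

**Step 2: the potential.** Let $\chi_0$ be smooth, equal to $0$ below $1.1$ and to $1$ above $1.2$. Put $\chi=\chi_0(v/r)\chi_0(v/v_0)$. For large $v_0$ it is supported in $\mathcal M\setminus\Sigma$. On each cylinder of constant $r$, define
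$$\Phi=P^{-1}(\chi u).$$

The operator $P$ does not depend on $r$, and it commutes with $\partial_v,\partial_r,r\partial_v,r\partial_r$ and $\Lambda$. On $\operatorname{supp}d\chi\subset\mathcal F$ we have $\chi u\in S^{2-p}$. So $\chi u$ obeys the bounds of Proposition 6. Uniformly in $r$, the weights satisfy $\mu_j(v',r)\lesssim(1+|v-v'|)^{N}\mu_j(v,r)$ for some $N$. Lemma 7 therefore gives $|W^I\partial_v^j\Phi|\lesssim\mu_j$.

For $t\ge10$, $j\le2$ and $\epsilon<q-1$, both cases in the definition of $\mu_j$ give $r^{j-2}\mu_j\lesssim r^2v^{-3}t^{1-q+\epsilon}$. By (4),
$$|H\Phi|\lesssim r^2v^{-3}t^{1-q+\epsilon}\qquad(t\ge10). \tag{14}$$

Lemma 7 also gives $\Phi\in S^{2-p}(\mathcal C)$. Indeed, $\chi u\in S^{2-p}$ where $v'\le1.9r$. For $v'>1.9r$ and $(v,r)\in\mathcal C$ we have $|v-v'|\gtrsim v'$, while all derivatives of $u$ are polynomially bounded. Hence
$$\gamma:=h-H\Phi\in S^{-p}(\mathcal C).$$

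**Step 3: the curvature of $\gamma$.** By (6), $\chi\psi_4$ is tempered on each cylinder. So (1), (2) and the injectivity of $P$ give
$$T_2\Phi=P^{-1}[T_2,\chi]u,\qquad \chi\bar\psi_4-\partial_r^4\Phi=P^{-1}\big([P,\chi]\bar\psi_4-[\partial_r^4,\chi]u\big).$$
The commutator terms are polynomially bounded with all derivatives. They are supported where $v\le1.2\max(r,v_0)$. By Lemma 7, both right sides are $O(v^{-\infty})$ on
$$U=\{v\ge1.4\max(r,v_0)\}\supset\mathcal C .$$
Since $\chi=1$ on $U$, (3) and the remark following it give
$$\mathrm{Ric}'[\gamma],\ \psi_0[\gamma],\ \psi_4[\gamma]=O(v^{-\infty})\quad\text{on }U. \tag{15}$$

**Step 4: reconstruction.** Take $\dot g$ and $X_0$ from Lemma 9, with a large order $N'$. Use (10) to define $X$ on $U$ by
$$(\mathcal L_Xg)(n,\cdot)=(\gamma-\dot g)(n,\cdot),\qquad X=X_0\ \text{ on }\{v=1.4r\}.$$
Applied to $X-X_0$, (10) shows that $X-X_0\in S^{1-N'}(\mathcal C)$. Thus $\gamma'=\gamma-\dot g-\mathcal L_Xg$ lies in $S^{-N'}(\mathcal C)$. On $U$ it satisfies $\gamma'(n,\cdot)=0$ and (15).

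Apply (9) to $\gamma'$, commute with $v\partial_v,\eth,\eth'$, and integrate inward from $\mathcal C$. The interval has length at most $\log v$ in $\log r$. For a given number of derivatives, Grönwall's inequality therefore loses a fixed power of $v$, independent of $N'$.

Taking $N'$ large, we obtain, for any $N$ and any prescribed number of derivatives,
$$h=\dot g+\mathcal L_Xg+H\Phi+O(v^{-N})\quad\text{on }U. \tag{16}$$
The set $\{t\ge10\}\setminus U$ is bounded, and Step 1 controls $h$ there. We extend $X$ over this set with controlled norm.

**Proof of Theorem 2.** Combine (14) with (16) for $N=8$. ∎

**Proof of Theorem 1.** Here $\dot g=0$ and $\gamma(n,\cdot)=0$, so $X$ has the form (11). On $\{v=1.4r\}$ it equals $X_0\in S^{1-p}(\mathcal C)$. Hence $f,z_0=O(v^{1-p})$ and $w_0=O(v^{-p})$, together with all their $v\partial_v,\eth,\eth'$ derivatives.

By (11), all $Z$-derivatives of $f$, $z$ and $rw$ are $O(v^{1-p})$ on $U$. The same is then true of the tetrad components of $X$, so
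$$|\mathcal L_Xg|\lesssim r^{-1}v^{1-p}. \tag{17}$$
Now combine (14), (16) and (17). ∎

**Proof of Theorem 3.** Take $F$ and $\delta\le1$ from Proposition 6. Since $v^7u\to F$ locally in $C^2$, we have $T_2F=0$. Let $G=P^{-1}F$, the stationary field with $\eth^4\bar G=F$. By (2), $T_2G=0$.

On $\{r\le R\}$, all derivatives of $P(\Phi-\chi v^{-7}G)$ are $O((1+|v|)^{-7-\delta})$. By Lemma 7, so are those of $\Phi-\chi v^{-7}G$. Hence
$$H\Phi=t^{-7}h_\infty+O(t^{-7-\delta}),\qquad h_\infty:=HG .$$
By (3), $h_\infty$ is a stationary ORG solution with $\zeta^4\psi_0[h_\infty]=F$. Now use (16). If $p>8$ and $h$ is in ORG, (17) allows $\mathcal L_Xg$ to be absorbed into the error, with a smaller $\delta$. ∎

*Remark.* When $F\ne0$, no gauge removes the tail. Suppose that $T_2\Phi=0$ with compactly supported data and tail $F_0\ne0$, which is the generic case in Price's law [Mi, MZ]. Then $H\Phi$ has compactly supported data, and its tail is $F=\eth^4\bar F_0\neq0$.

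## 8. Proof of Theorem 4

**(a)** Let $X$ have the form (11), and put $y=a\cos\theta$. Start from
$$|\zeta|^2\operatorname{div}X=|\zeta|^2\partial_vf+\partial_r(|\zeta|^2z)+\operatorname{Re}D'(|\zeta|^2w).$$
Using $|\zeta|^2w=\zeta^2w_0+\zeta Df$ and $\operatorname{Im}D'Df=2y\,\partial_vf$, this becomes
$$|\zeta|^2\operatorname{div}X=(r^2-y^2)\big(\operatorname{Re}D'w_0-2\partial_vf\big)+r\big(2z_0+\operatorname{Re}D'Df+2y\operatorname{Im}D'w_0\big).$$

Let $Y=3\cos^2\theta-1$ and $A=v^{1-p}\eth Y$. Choose
$$f=\operatorname{Re}D'A,\qquad w_0=2\partial_vA,\qquad z_0=-\tfrac12\operatorname{Re}D'Df-y\operatorname{Im}D'w_0 .$$
Then $\operatorname{div}X=0$, so $h=\mathcal L_Xg$ is an ORG solution. Since $v$ is comparable to $r$ on $\Sigma$, it has data of order $-p$.

Locally $v^{p-1}h\to\mathcal L_{X_*}g$, where $X_*$ is a stationary field of the form (11) with $f=-6Y$ and $w_0=0$. Every Killing field of Kerr, including the case $a=0$, commutes with $\partial_r$. The field $X_*$ does not, because its component $w=-6\eth Y/\bar\zeta$ depends on $r$. So $\mathcal L_{X_*}g\ne0$.

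**(b)** The spin-weight $2$ field $\Phi_0=\Delta^2\sin^2\theta$ satisfies $T_2\Phi_0=0$ and $P\Phi_0=24\Phi_0$. Fix a spatial point $x_0$ where $\Phi_0\ne0$.

Cut off the Cauchy data of $\lambda^{-p-2}\Phi_0$ on $\{\lambda\le r\le2\lambda\}$, and let $\Phi_\lambda$ be the resulting solution of $T_2\Phi_\lambda=0$. As $\lambda\to\infty$, these data remain bounded in the Fréchet space of data of order $2-p$. By finite speed of propagation, $\Phi_\lambda=\lambda^{-p-2}\Phi_0$ near $(v,x_0)$ for $v=c\lambda$, with $c>0$ small and fixed.

Therefore the continuous functionals
$$\Phi\longmapsto v^{p+2+\epsilon}(P\Phi)(v,x_0)$$
are not equicontinuous as $v\to\infty$. By the Banach–Steinhaus theorem, they are unbounded on a single solution $\Phi$ with data of order $2-p$. By (3) and (4), $h=H\Phi$ is an ORG solution with data of order $-p$ and $\zeta^4\psi_0[h]=P\Phi$. ∎

## References

* [AAG] Y. Angelopoulos, S. Aretakis, D. Gajic, *Late-time asymptotics for the wave equation on spherically symmetric, stationary spacetimes*, Adv. Math. 323 (2018), 529–621.
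* [ABBM] L. Andersson, T. Bäckdahl, P. Blue, S. Ma, *Stability for linearized gravity on the Kerr spacetime*, arXiv:1903.03859.
* [BGL] R. Berens, T. Gravely, A. Lupsasca, *Gravitational waves on Kerr black holes I*, arXiv:2403.20311.
* [C] P. Chrzanowski, Phys. Rev. D 11 (1975), 2042.
* [GHZ] S. Green, S. Hollands, P. Zimmerman, *Teukolsky formalism for nonlinear Kerr perturbations*, Class. Quantum Grav. 37 (2020), 075001.
* [H] P. Hintz, *Nonlinear stability of subextremal Kerr black holes*, arXiv:2606.28253.
* [HHV] D. Häfner, P. Hintz, A. Vasy, *Linear stability of Kerr black holes in the full subextremal range*, arXiv:2506.21183.
* [HT] S. Hollands, V. Toomani, *Metric reconstruction in Kerr spacetime*, arXiv:2405.18604.
* [KC] L. Kegeles, J. Cohen, Phys. Rev. D 19 (1979), 1641.
* [Mi] P. Millet, *Optimal decay for solutions of the Teukolsky equation on the Kerr metric for the full subextremal range $|a|<M$*, arXiv:2302.06946.
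* [MZ] S. Ma, L. Zhang, *Sharp decay for Teukolsky equation in Kerr spacetimes*, Comm. Math. Phys. 401 (2023), 333–434.
* [PSW] L. Price, K. Shankar, B. Whiting, Class. Quantum Grav. 24 (2007), 2367.
* [S] J. Szeftel, *Kerr stability in the full subextremal range*, arXiv:2609.40068.
* [ST] Y. Shlapentokh-Rothman, R. Teixeira da Costa, arXiv:2007.07211 and arXiv:2302.08916.
* [W1] R. Wald, *On perturbations of a Kerr black hole*, J. Math. Phys. 14 (1973), 1453.
* [W2] R. Wald, Phys. Rev. Lett. 41 (1978), 203.
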